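\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpt}{\mathbb{F}_p^\times}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
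\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title{Algebraic twists of cusp forms without Hecke operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fouvry, Kowalski and Michel proved, by amplification, that the Hecke eigenvalues of a modular form do not correlate with trace functions modulo a prime $p$. We show that the phenomenon does not depend on the arithmetic of the form: it holds with a power saving for every cusp form on every non-uniform lattice of $\SL_2(\Rr)$. The saving is $1/48$ outside one explicit family of trace functions. The argument gives three more results, which appear to be new even for $\SL_2(\Zz)$. We obtain the same saving for twists by sequences $K(g^n)$, such as $e(2^n/p)$. We lower from $p^{7/8+\eps}$ to $p^{1/2+\eps}$ the length of the intervals on which twisted Hecke orbits are known to cancel, for every isotypic trace function other than a polynomial phase. We beat the Plancherel bound for twists of several cusp forms by $K(a_1n_1+\dots+a_rn_r)$, uniformly in the $a_i$. The proofs compare the polynomial complexity of unipotent orbits with the independence of the translates of a trace function.
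\end{abstract}

\maketitle

\section{Introduction}

We start by describing the sums to be estimated. Let $\Gamma$ be a lattice in $\SL_2(\Rr)$ containing $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Every non-uniform lattice is conjugate to such a group. Let $f$ be a cusp form for $\Gamma$, either holomorphic of integral weight $\nu$ or a Maass form of weight $0$. Its coefficients are normalized by
$$f(z)=\sum_{n\geq1}\rho_f(n)n^{\frac{\nu-1}{2}}e(nz)\qquad\text{or}\qquad f(z)=\sum_{n\neq0}\rho_f(n)y^{\frac12}K_{it}(2\pi|n|y)e(nx),$$
where $z=x+iy$ and $e(z)=e^{2\pi iz}$. For $V\in C_c^\infty((0,\infty))$ and a function $K:\Fp\to\Cc$, put
$$S_V(f,K;X)=\sum_{n\geq1}\rho_f(n)K(n)V(n/X).$$
The basic result on these sums is proved in \cite{FKM15}.

\begin{thm*}[Fouvry--Kowalski--Michel]
If $f$ is a Hecke eigenform for $\Gamma_0(N)$ and $K$ is an isotypic trace function modulo $p$, then $S_V(f,K;p)\ll p^{1-\delta}$ for all $\delta<1/8$. The implied constant depends on $f$, $V$, $\delta$ and, polynomially, on $\cond(K)$.
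\end{thm*}

The same paper deduces that the points $(\tau+x)/p$ of a Hecke orbit, weighted by $K(x)$, cancel when $x$ runs over an interval of length at least $p^{7/8+\eps}$. Nadarajan \cite{Na24} extended the theorem to number fields, under a condition on the Fourier--M\"obius group of $K$. There are versions in higher rank and for composite moduli, see for instance \cite{KLMS20,LM26}.

These works use Hecke operators, or Voronoi summation to many moduli, and so they need an arithmetic group. The amplification in \cite{FKM15,Na24} has a second requirement: the Fourier transform of the twist has to remain algebraic when it is composed with a M\"obius transformation. Here we give a proof which needs neither. It applies, for example, to the non-arithmetic Hecke triangle groups, for which we know of no earlier bound of this kind.

\subsection{Trivial bound}\label{triv}
Since $f$ is cuspidal, Wilton's bound
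\begin{equation}\label{wilton}
\sum_{n\geq1}\rho_f(n)V(n/X)e(n\alpha)\ll X^{1/2}
\end{equation}
holds uniformly in $\alpha\in\Rr$ (see Lemma \ref{vector}). By Parseval's identity and the Cauchy--Schwarz inequality, the twist of $\rho_f(n)V(n/X)$ by any bounded sequence is therefore $O(X)$. This is the bound to beat.

A \emph{polynomial phase} is a trace function $\gamma\, e(P(x)/p)$, with $\gamma\in\Cc$ and $P$ a polynomial of bounded degree. This term and the others used below are defined precisely in \S\ref{trace}. Our results are as follows.

\begin{mainthm}\label{mt1}
Let $\Gamma$ and $f$ be as above, and let $K$ be an isotypic trace function modulo $p$ with $\cond(K)\leq c$. There is $\delta=\delta(\Gamma,c)>0$ such that
$$S_V(f,K;p)\ll_{f,V,c}p^{1-\delta}.$$
If $K$ is not the Fourier transform of a polynomial phase of degree at least $2$, then for every integer $k\geq4$ and every $X\geq2$ we have
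\begin{equation}\label{mainbound}
S_V(f,K;X)\ll_{f,V,c,k}X\Big(\frac{p^{1-\frac1{2k}}}{X}\Big)^{\frac{k-3}{2k}}\log X.
\end{equation}
\end{mainthm}

With $k=6$ and $X=p$, the bound \eqref{mainbound} is $p^{1-1/48}\log p$. With $k=4$ it saves a power as soon as $X\geq p^{7/8+\eps}$. The next theorem replaces the additive group by the multiplicative group.

\begin{mainthm}\label{mt2}
Let $\Gamma$ and $f$ be as above. Let $K$ be the trace function of a geometrically irreducible trace sheaf of conductor at most $c$, whose local monodromy at $0$ or at $\infty$ has a non-zero tame part. For every $g\in\Fpt$, every integer $k\geq4$ and every $X\geq 2$, we have
$$\sum_{n\geq1}\rho_f(n)K(g^n)V(n/X)\ll_{f,V,c,k}X\Big(\frac{p^{1-\frac1{2k}}}{X}\Big)^{\frac{k-3}{2k}}\log X.$$
\end{mainthm}

For instance, each of the sums
$$\sum_n\rho_f(n)e\Big(\frac{2^n}{p}\Big)V\Big(\frac np\Big),\qquad\sum_n\rho_f(n)\Big(\frac{2^n-1}{p}\Big)V\Big(\frac np\Big),\qquad\sum_n\rho_f(n)\Kl_2(2^n;p)V\Big(\frac np\Big)$$
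is $O(p^{47/48}\log p)$.

Both bounds rest on the fact that a horocycle orbit contains few essentially different blocks. The remaining theorems hold for all sequences with this property.

\begin{defn}\label{complexity}
A sequence $F:\Zz\to\Cc$ with $|F|\leq1$ has \emph{complexity $(A,C)$} if, for every integer $H\geq1$, there is a set of at most $CH^A$ vectors $w\in\Cc^H$ with $\|w\|_\infty\leq1$ such that each block $(F(x+1),\dots,F(x+H))$, $x\in\Zz$, is within $1/H$ of one of them in the sup norm.
\end{defn}

\begin{mainthm}\label{mt3}
Let $K$ be an isotypic trace function modulo $p$ with $\cond(K)\leq c$, which is not a polynomial phase. Let $F$ have complexity $(A,C)$ and let $\eps>0$. There is $\delta=\delta(A,\eps)>0$ such that
$$\sum_{x\in I}K(x)F(x)\ll_{A,C,c,\eps}|I|\,p^{-\delta}$$
for every interval $I$ with $p^{1/2+\eps}\leq|I|\leq p$.
\end{mainthm}

By Proposition \ref{unip}, this applies to every orbit of every unipotent flow, uniformly in the starting point. Hecke orbits are a special case.

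\begin{cor}\label{hecke}
Let $K$ be as in Main Theorem \ref{mt3}. For every $\eps>0$ there is $\delta=\delta(\eps)>0$ such that, for $\varphi\in C_c^\infty(\Gamma\backslash\Hh)$, $\tau\in\Hh$ and $p^{1/2+\eps}\leq|I|\leq p$,
$$\frac1{|I|}\sum_{x\in I}K(x)\,\varphi\Big(\frac{\tau+x}{p}\Big)\ll_{\varphi,\tau,c,\eps}p^{-\delta}.$$
\end{cor}

Over a full period we can treat several sequences at once, each dilated by an arbitrary residue. The product of such dilates need not have small complexity.

\begin{mainthm}\label{mt4}
Let $K$ be as in Main Theorem \ref{mt3}, and let $F_1,\dots,F_r$ be $p$-periodic sequences of complexity $(A,C)$. There is $\delta=\delta(A,r)>0$ such that, uniformly in $a_1,\dots,a_r\in\Fpt$,
$$\sum_{x\in\Fp}K(x)F_1(a_1x)\cdots F_r(a_rx)\ll_{A,C,c,r}p^{1-\delta}.$$
\end{mainthm}

\begin{cor}\label{multi}
Let $f_1,\dots,f_r$ be cusp forms for lattices $\Gamma_1,\dots,\Gamma_r$ as above. Let $K$ be a Fourier trace function with $\cond(K)\leq c$, whose Fourier transform is not a polynomial phase. There is $\delta=\delta(r)>0$ such that, uniformly in $a_1,\dots,a_r\in\Fpt$,
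$$\sum_{n_1,\dots,n_r\geq1}K(a_1n_1+\dots+a_rn_r)\prod_{i=1}^r\rho_{f_i}(n_i)V(n_i/p)\ll_{f_1,\dots,f_r,V,c}p^{\frac{r+1}{2}-\delta}.$$
\end{cor}

\begin{rmk}
We comment on the scope of these statements and on the sources of the method.
\begin{enumerate}
\item For congruence groups, Main Theorem \ref{mt1} is weaker than the theorem of \cite{FKM15}. We do not improve the exponent $1/8$, and we do not make the dependence on the conductor explicit. The gain in that theorem is the class of groups.

\item Main Theorem \ref{mt2} appears to be new for $\Gamma=\SL_2(\Zz)$. When $g$ is a primitive root, the Fourier coefficients of $n\mapsto e(g^n/p)$ are Gauss sums indexed by $\Zz/(p-1)\Zz$. M\"obius transformations of this index have no algebraic meaning, so Deligne's theorem does not control the correlation sums produced by an amplifier.

\item Main Theorem \ref{mt3} allows $F=1$. Its exponent $1/2$ therefore cannot be lowered without going below the P\'olya--Vinogradov range for general trace functions. Polynomial phases have to be excluded, since for them one can take $F=\ov K$ up to a scalar.

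\item In Corollary \ref{multi}, Fourier inversion and \eqref{wilton} give $p^{(r+1)/2}$. For $r=2$ this is the Plancherel bound, which is sharp for general bounded coefficients. The companion problem without the weight $K(x)$ in Main Theorem \ref{mt4}, for two horocycles, is the unipotent mixing problem of Blomer and Michel \cite{BM23}. Our proof needs the weight and says nothing about that problem.

\item Taking high moments of short shifted sums goes back to Davenport--Erd\H os \cite{DE52} and Burgess \cite{Bu62}. Playing such moments against a count of blocks is the argument by which Chowla's conjecture implies Sarnak's \cite{Sa10}. The polynomial growth of that count for unipotent flows is well known, see \cite{KVW19}. Our estimates for sums of products follow the method of \cite{Ka90,FKM15b}, which already covers many sheaves.

\item The earlier results closest to Main Theorem \ref{mt3} are the inverse theorem for Gowers norms of trace functions \cite{FKM13} and the work of Drappeau and M\"ullner \cite{DM18} on automatic sequences. Individual Fourier coefficients on general lattices were bounded by Good \cite{Go81} and Bernstein--Reznikov \cite{BR99}. Venkatesh \cite[\S3]{Ve10} gave a dynamical proof of such a bound, which we use for polynomial phases.
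\end{enumerate}
\end{rmk}

\section{Notations and preliminaries on automorphic forms}

\subsection{Subgroups and norms}
We write $\Ex$ for the average over a finite set. Let $G=\SL_2(\Rr)$ and
$$u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bar u(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},$$
so that
\begin{equation}\label{comm}
u(x)a(y)u(t)=u(x+yt)a(y).
\end{equation}
The set
$$\Omega=\{\bar u(s_1)a(e^{s_2})u(s_3):s\in[-1,1]^3\}$$
is a compact neighbourhood of the identity. The Lie algebra acts on functions on $\Gamma\backslash G$ by differentiation on the right. We fix a basis of it, and denote by $\mc S_j(\Psi)$ the largest sup norm of a derivative of $\Psi$ of order at most $j$.

\subsection{The height}
Choose scaling matrices $\sigma_{\mf a}$ for the finitely many cusps of $\Gamma$. The height of $g\in G$ is
$$\hgt(g)=\max_{\mf a}\max_{\gamma\in\Gamma}\operatorname{Im}(\sigma_{\mf a}^{-1}\gamma g\cdot i).$$
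Its logarithm is a $1$-Lipschitz function of $g\cdot i\in\Hh$. Consequently
\begin{equation}\label{height}
\hgt(u(x)a(1/X))\ll X\quad(x\in\Rr,\ X\geq1),\qquad \hgt(gu(t))\gg\frac{\hgt(g)}{1+t^2}.
\end{equation}

\begin{lemma}[Covering]\label{cover}
For $Y\geq2$, the points of height at most $Y$ lie in a union of $O_\Gamma(\log Y)$ sets $\Gamma g_j\Omega$.
\end{lemma}

\begin{proof}
Modulo $\Gamma$, these points lie in a fixed compact set or in one of the sets $\sigma_{\mf a}u(x)a(y)\SO(2)$ with $|x|\leq1$ and $1\leq y\leq Y$. If $e^l\leq y\leq e^{l+1}$ with $l\geq0$, then $u(x)a(y)=a(e^l)u(xe^{-l})a(ye^{-l})$. So each of these $O(\log Y)$ slices lies in a left translate of one fixed compact set, and finitely many left translates of $\Omega$ cover that set.
\end{proof}

\subsection{Additive twists as values of an automorphic function}

\begin{lemma}\label{vector}
Given $f$ and $V$, there is a smooth function $\Phi$ on $\Gamma\backslash G$ such that $\mc S_j(\Phi)<\infty$ for all $j$, $\Phi(g)\ll\hgt(g)^{-1}$, and
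\begin{equation}\label{addtwist}
\sum_{n\geq1}\rho_f(n)V(n/X)e(n\alpha)=X^{1/2}\,\Phi(u(\alpha)a(1/X))\qquad(\alpha\in\Rr,\ X>0).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be the usual lift of $f$ to $\Gamma\backslash G$. It decays rapidly at the cusps, together with all its derivatives, and
$$\phi(u(x)a(y))=\sum_{n}\rho_f(n)|n|^{-1/2}W(|n|y)e(nx),$$
where $W(y)=y^{\nu/2}e^{-2\pi y}$ or $W(y)=y^{1/2}K_{it}(2\pi y)$. As $W(y)\neq0$ for large $y$, there is $y_0>0$ such that $W(y_0\xi)\neq0$ on the support of $V$. Let $h$ be the Schwartz function with
$$\int_\Rr h(t)e(\xi t)\,dt=\frac{\xi^{1/2}V(\xi)}{W(y_0\xi)},$$
the right side being $0$ outside the support of $V$. Put $\Phi(g)=\int h(t)\phi(gu(t)a(y_0))\,dt$. Then \eqref{addtwist} follows from \eqref{comm}. The derivatives of $\Phi$ are bounded because $\Ad(u(t))$ is a polynomial in $t$. The decay of $\Phi$ follows from that of $\phi$ and from \eqref{height}.
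\end{proof}

\subsection{Fourier coefficients along closed horocycles}
The next lemma is due to Venkatesh \cite[\S3]{Ve10}. It is needed only in \S\ref{polyphase}.

\begin{lemma}\label{venk}
There are $\delta_0>0$ and $j\geq2$, depending only on $\Gamma$, such that for every smooth $\Psi$ on $\Gamma\backslash G$, every integer $m\neq0$ and $0<y\leq1$,
$$\int_0^1\Psi(u(x)a(y))e(-mx)\,dx\ll_\Gamma\mc S_j(\Psi)\,y^{\delta_0}.$$
\end{lemma}

\begin{proof}
We recall the argument. The spectral gap of $\Gamma$ has two standard consequences (see \cite{Sa81,Ve10}). For some $j\geq 2$ and $0<\beta<1$, the average of any $\Psi$ over the closed horocycle $\{u(x)a(y)\}$ equals its mean over $\Gamma\backslash G$ up to $O(\mc S_j(\Psi)y^\beta)$. Moreover $\langle\Psi(\cdot\,u(t)),\Psi\rangle\ll\mc S_j(\Psi)^2(1+|t|)^{-\beta}$ when $\Psi$ has mean zero.

Since $m\neq0$, we may assume that $\Psi$ has mean zero. By \eqref{comm}, the integral does not change if $\Psi$ is replaced by $\Psi_T=T^{-1}\int_0^Te(-myt)\Psi(\cdot\,u(t))\,dt$, where $T\geq1$. We use the Cauchy--Schwarz inequality, apply the first fact to $|\Psi_T|^2$ and bound the mean of $|\Psi_T|^2$ by the second. The square of the integral is then $\ll\mc S_j(\Psi)^2(T^{-\beta}+T^{2j}y^\beta)$. Take $T=y^{-\beta/(4j)}$.
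\end{proof}

\section{Preliminaries on trace functions}\label{trace}

\subsection{Definitions}
Fix a prime $\ell\neq p$ and an isomorphism $\ov{\mathbb Q}_\ell\simeq\Cc$. A \emph{trace sheaf} is a middle-extension $\ell$-adic sheaf $\mc F$ on $\Aa^1_{\Fp}$ which is pure of weight $0$ on its lisse locus. Its conductor is the sum of its rank, its number of singular points on $\mathbb P^1$ and its Swan conductors.

An \emph{isotypic trace function} is the trace function $K$ of a trace sheaf $\mc F$ which is geometrically a sum of copies of one irreducible sheaf $\mc G$. We regard $\mc F$ as part of the data and write $\cond(K)$ for its conductor. One has $\|K\|_\infty\leq\cond(K)$.

We call $K$ a \emph{polynomial phase} if $\mc G$ has rank one and is lisse on $\Aa^1$. If $p>\cond(K)$, Artin--Schreier theory shows that in this case $K(x)=\gamma\, e(P(x)/p)$, with $|\gamma|\leq\cond(K)$, $P\in\Fp[X]$ and $\deg P\leq\cond(K)$.

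We call $K$ a \emph{Fourier trace function} if it is isotypic and is not a polynomial phase of degree at most $1$. Then
$$\wh K(x)=p^{-1/2}\sum_{n\in\Fp}K(n)e(-nx/p)$$
is, up to sign, again a Fourier trace function, of conductor at most $10\cond(K)^2$ \cite[\S8]{FKM15}.

\subsection{The Riemann hypothesis}
We use Deligne's theorem \cite{De80} in the following form, see \cite[Prop.~1.1]{FKM15b}.

\begin{thm}\label{RH}
Let $\mc F_1,\dots,\mc F_m$ be trace sheaves of conductor at most $c$, with trace functions $K_1,\dots,K_m$. Suppose that, on an open set where they are all lisse, $\mc F_1\otimes\dots\otimes\mc F_m$ has no geometrically trivial constituent. Then $\sum_{x\in\Fp}K_1(x)\cdots K_m(x)\ll_{c,m}p^{1/2}$.
\end{thm}

The complex conjugate of a trace function is the trace function of the dual sheaf. Below, $z^{\sigma}$ stands for either $z$ or $\ov z$, according to the choice of a symbol $\sigma$.

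\subsection{Examples}
The following functions are not polynomial phases:
\begin{enumerate}
\item $\chi(R(x))$, where $\chi$ has order $d\geq 2$ and the rational function $R$ is not a constant multiple of a $d$-th power;
\item $e(R(x)/p)$, where $R$ has a finite pole of order less than $p$;
\item the hyper-Kloosterman sums $\Kl_m(x;p)$ with $m\geq2$, and more generally the trace function of any geometrically irreducible trace sheaf of rank at least $2$.
\end{enumerate}
The hypothesis of Main Theorem \ref{mt2} holds for $\chi(R(x))$, for $e(P(x)/p)$ with $P$ a polynomial, and for $\Kl_m(ax;p)$ with $a\in\Fpt$. Indeed the corresponding sheaves are tame at $0$.

\section{The blocks of a unipotent orbit}

Nearby horocycle orbits stay close for a time $B$ if their starting points differ by at most $B^{-2}$, $B^{-1}$ and $1$ in the directions of $\bar u$, $a$ and $u$. So there are about $B^3$ different segments of length $B$. The first proposition states this in the form that we need. An estimate which holds for each fixed choice of coefficients remains true, at the cost of a factor $B^3\log X$, when the coefficients are read along a varying segment.

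\begin{prop}\label{sobolev}
Let $\mc A$ and $\mc B$ be finite sets, $z:\mc A\times\mc B\to\Cc$ and $m\geq1$. Suppose that
$$\Ex_{\xi\in\mc A}\Big|\Ex_{b\in\mc B}w_b\,z(\xi,b)\Big|^m\leq M$$
for all $w\in\Cc^{\mc B}$ with $\|w\|_\infty\leq1$. Let $B\geq1$, $X\geq2$, $t_b\in[0,B]$ and $\alpha_\xi\in\Rr$, and put $g_\xi=u(\alpha_\xi)a(1/X)$. Then, for every smooth $\Phi$ on $\Gamma\backslash G$,
$$\Ex_{\xi\in\mc A}\Big|\Ex_{b\in\mc B}\Phi(g_\xi u(t_b))\,z(\xi,b)\Big|^m\ll_{\Gamma,m}\mc S_3(\Phi)^m\,MB^3\log X.$$
\end{prop}

\begin{proof}
By \eqref{height} and Lemma \ref{cover}, all the $g_\xi$ lie in a union of $O(\log X)$ sets $\Gamma g\Omega$. Fix one of them, and for $s\in[-1,1]^3$ put
$$\phi_b(s)=\Phi\big(g\,\bar u(s_1)a(e^{s_2})u(s_3+t_b)\big),\qquad Z_\xi(s)=\Ex_{b\in\mc B}\phi_b(s)z(\xi,b).$$
It suffices to show that $\Ex_\xi\sup_s|Z_\xi(s)|^m\ll\mc S_3(\Phi)^mMB^3$.

Let $E_1,E_2,E_3$ be the generators of the one-parameter groups $\bar u(s)$, $a(e^s)$, $u(s)$. Replacing $s$ by $s+s'$ multiplies the argument of $\Phi$ on the right by $\exp(s_1'Y_1)\exp(s_2'Y_2)\exp(s_3'E_3)$, where
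$$Y_1=\Ad\big(a(e^{s_2})u(s_3+t_b)\big)^{-1}E_1,\qquad Y_2=\Ad\big(u(s_3+t_b)\big)^{-1}E_2.$$
We have $\|Y_1\|\ll B^2$ and $\|Y_2\|\ll B$. For $i\in\{0,1\}^3$ let $D^i=(B^{-2}\partial_1)^{i_1}(B^{-1}\partial_2)^{i_2}\partial_3^{i_3}$. It follows that
\begin{equation}\label{deriv}
D^i\phi_b(s)\ll\mc S_3(\Phi).
\end{equation}

Let $\psi\in C^1([-1,1])$ and $\lambda\geq1$. On a subinterval $J$ of length $1/\lambda$ we have $|\psi|\leq\lambda\int_J(|\psi|+|\psi'|/\lambda)$. Jensen's inequality then gives
$$\sup|\psi|^m\ll_m\lambda\int_{-1}^1\big(|\psi|^m+|\psi'/\lambda|^m\big).$$
We apply this in the three variables in turn, with $\lambda=B^2$, $B$ and $1$, and get
$$\sup_s|Z_\xi(s)|^m\ll_m B^3\sum_{i\in\{0,1\}^3}\int_{[-1,1]^3}\Big|\Ex_{b\in\mc B}D^i\phi_b(s)\,z(\xi,b)\Big|^mds.$$
The coefficients $D^i\phi_b(s)$ do not depend on $\xi$. Averaging over $\xi$, and using \eqref{deriv} and the hypothesis, finishes the proof.
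\end{proof}

When the exponent does not matter, a cruder count works in every Lie group.

\begin{prop}\label{unip}
Let $L$ be a Lie group of dimension $d$, $\Lambda$ a discrete subgroup, and $u\in L$ an element with $\Ad(u)$ unipotent. Let $\phi:\Lambda\backslash L\to\Cc$ satisfy $|\phi|\leq1$ and $\phi(g\exp Y)-\phi(g)\ll\|Y\|$. Suppose that there is a compact set $\omega\subset L$ such that, for every $H\geq1$, the set $\{|\phi|>1/H\}$ lies in a union of $O(H)$ sets $\Lambda g_j\omega$. Then for every $g\in L$ the sequence $x\mapsto\phi(gu^x)$ has complexity $(d^2+2,C)$, with $C$ independent of $g$.
\end{prop}

\begin{proof}
A block whose entries are all at most $1/H$ in absolute value is approximated by the zero vector. For any other block there are $j$ and $1\leq b_0\leq H$ with $gu^{x+b_0}\in\Lambda g_j\omega$.

Let $\varrho=\eta H^{-d}$, where $\eta>0$ is a small constant. Cover $\omega$ by $O(\varrho^{-d})$ sets $h_l\exp\{Y:\|Y\|\leq\varrho\}$. Then $gu^{x+b_0}\in\Lambda g_jh_l\exp Y$ for some $l$ and some $\|Y\|\leq\varrho$. For $1\leq b\leq H$ we have $\|\Ad(u^{b_0-b})\|\ll H^{d-1}$, and so
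$$\phi(gu^{x+b})=\phi\big(g_jh_lu^{b-b_0}\exp(\Ad(u^{b_0-b})Y)\big)=\phi(g_jh_lu^{b-b_0})+O(\eta/H).$$
The error is at most $1/H$ if $\eta$ is small enough. The approximating vector depends only on $(j,l,b_0)$, and there are $O(H^{d^2+2})$ such triples.
\end{proof}

Up to a constant factor, the hypotheses hold for every smooth compactly supported function. By Lemma \ref{cover} they also hold for the function $\Phi$ of Lemma \ref{vector}.

\section{Strategy of the proof}

By Fourier inversion and \eqref{addtwist}, the sum $S_V(f,K;X)$ is the correlation of $\wh K$ with the values of $\Phi$ along a horocycle. We cut the horocycle into short segments. The translates of $\wh K$ behave like independent random variables, so a short block of $\wh K$ very rarely correlates with a given segment. There are so few segments that, for most blocks, none of them correlates.

The required form of independence uses the following notion.

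\begin{defn}
Let $\mc A$ be a finite abelian group, and let $\Sigma\subset\mc A$ be a symmetric set containing $0$. An entry $b_i$ of a tuple $(b_1,\dots,b_m)\in\mc A^m$ is \emph{$\Sigma$-isolated} if $b_i-b_j\notin\Sigma$ for all $j\neq i$.
\end{defn}

The next two propositions are proved in \S\ref{geom}.

\begin{prop}[Additive translates]\label{indadd}
Let $K$ be an isotypic trace function with $\cond(K)\leq c$ which is not a polynomial phase, and let $p$ be large in terms of $c$. There is a symmetric set $\Sigma\subset\Fp$ containing $0$, with $|\Sigma|\ll_c1$, such that
$$\Ex_{x\in\Fp}\prod_{j=1}^mK(x+b_j)^{\sigma_j}\ll_{c,m}p^{-1/2}$$
for all $m\geq1$, all $\sigma_j$, and all tuples $(b_j)$ with a $\Sigma$-isolated entry.
\end{prop}

\begin{prop}[Translates of the Mellin transform]\label{indmult}
Let $K$ be as in Main Theorem \ref{mt2}, and assume that its sheaf is not geometrically isomorphic to a Kummer sheaf (the constant sheaf included). Let $\mc A$ be the group of characters of $\Fpt$, and put
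$$\kappa(\chi)=(p-1)^{-1/2}\sum_{x\in\Fpt}K(x)\ov\chi(x).$$
Then $\kappa\ll_c1$. Moreover there is a symmetric set $\Sigma\subset\mc A$ containing the trivial character, with $|\Sigma|\ll_c1$, such that
$$\Ex_{\chi\in\mc A}\prod_{j=1}^m\kappa(\chi\eta_j)^{\sigma_j}\ll_{c,m}p^{-1/2}$$
for all $m\geq1$, all $\sigma_j$, and all tuples $(\eta_j)$ with a $\Sigma$-isolated entry.
\end{prop}

Few tuples lack an isolated entry.

\begin{lemma}[Counting tuples]\label{count}
For $\mc B\subset\mc A$, the number of tuples in $\mc B^{2k}$ with no $\Sigma$-isolated entry is $O_{k,|\Sigma|}(|\mc B|^k)$.
\end{lemma}

\begin{proof}
Join $i$ and $j$ when $b_i-b_j\in\Sigma$. The resulting graph on $2k$ vertices has no isolated vertex, so it has at most $k$ components. Given the graph and one entry in each component, at most $|\Sigma|^{2k}$ tuples remain.
\end{proof}

\begin{lemma}[Moments]\label{moment}
Let $(\mc A,\kappa)$ be either $(\Fp,K)$ as in Proposition \ref{indadd}, or the pair of Proposition \ref{indmult}, written additively. For every non-empty $\mc B\subset\mc A$, every $k\geq1$ and all $|w_b|\leq1$,
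$$\Ex_{\xi\in\mc A}\Big|\Ex_{b\in\mc B}w_b\,\kappa(\xi+b)\Big|^{2k}\ll_{c,k}|\mc B|^{-k}+p^{-1/2}.$$
\end{lemma}

\begin{proof}
Expand the power. The tuples with an isolated entry contribute $O(p^{-1/2})$. The others contribute $O(|\mc B|^{-k})$, by Lemma \ref{count} and the boundedness of $\kappa$.
\end{proof}

\section{Proof of the main theorems}

We may assume throughout that $p$ is large in terms of $c$. For bounded $p$, the first two theorems follow from \eqref{wilton} and the other two are trivial.

\subsection{Proof of the bound \eqref{mainbound} and of Main Theorem \ref{mt2}}\label{generic}
Let $\lambda(n)=K(n)$ in the first case and $\lambda(n)=K(g^n)$ in the second, and put $S=\sum_n\rho_f(n)\lambda(n)V(n/X)$. If $K$ is not a Fourier trace function in the first case, or comes from a Kummer sheaf in the second, then $\lambda(n)$ is a bounded multiple of some $e(n\alpha)$, and \eqref{wilton} suffices. We exclude these cases.

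By Fourier inversion,
$$\lambda(n)=|\mc A|^{-1/2}\sum_{\xi\in\mc A}\kappa(\xi)e(n\theta(\xi))$$
for a homomorphism $\theta:\mc A\to\Rr/\Zz$. In the first case $\mc A=\Fp$, $\kappa=\wh K$ and $\theta(\xi)=\xi/p$. In the second, $\mc A$ and $\kappa$ are as in Proposition \ref{indmult} and $e(\theta(\chi))=\chi(g)$. Lemma \ref{moment} applies to $(\mc A,\kappa)$ in both cases. By \eqref{addtwist},
\begin{equation}\label{period}
S=(X|\mc A|)^{1/2}\Ex_{\xi\in\mc A}\kappa(\xi)\Phi(g_\xi),\qquad g_\xi=u(\theta(\xi))a(1/X).
\end{equation}

Put $X_0=p^{1-1/(2k)}$. If $X\leq X_0$, the claimed bound follows from the trivial bound of \S\ref{triv}. So we suppose that $B=X/X_0\geq1$. Let $\mc B$ be the set of $b\in\mc A$ such that $\theta(b)$ has a representative $\theta_b$ in $[0,1/X_0)$. If the image of $\theta$ has order $T$, then $\lceil T/X_0\rceil$ of its elements lie in this interval. Hence
$$|\mc B|\geq|\mc A|/X_0\gg p^{1/(2k)}.$$

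Let $t_b=X\theta_b\in[0,B]$. By \eqref{comm} we have $\Gamma g_{\xi+b}=\Gamma g_\xi u(t_b)$. We replace $\xi$ by $\xi+b$ in \eqref{period} and average over $b$, which gives
$$S=(X|\mc A|)^{1/2}\Ex_{\xi\in\mc A}\Ex_{b\in\mc B}\Phi(g_\xi u(t_b))\,\kappa(\xi+b).$$
By Lemma \ref{moment}, the hypothesis of Proposition \ref{sobolev} holds for $z(\xi,b)=\kappa(\xi+b)$, with $m=2k$ and $M\ll p^{-1/2}$. H\"older's inequality and that proposition yield
$$S\ll(Xp)^{1/2}\big(p^{-1/2}B^3\log X\big)^{\frac1{2k}}=X\,B^{-\frac12+\frac3{2k}}(\log X)^{\frac1{2k}}.$$
This proves \eqref{mainbound} and Main Theorem \ref{mt2}.\qed

\subsection{End of the proof of Main Theorem \ref{mt1}}\label{polyphase}
It remains to treat $X=p$ when $\wh K(x)=\gamma\, e(P(x)/p)$. Here the degree $d$ of $P$ satisfies $2\leq d\leq10c^2<p$. By \eqref{period} we have $S\ll p|E|$, where
$$E=\Ex_{x\in\Fp}e(P(x)/p)\Phi(g_x),\qquad g_x=u(x/p)a(1/p),\qquad g_{x+h}=g_xu(h).$$

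Let $2\leq H<p$ be an integer. For a bounded function $Q$ on $\Fp$, van der Corput's inequality gives
$$\Big|\Ex_xQ(x)\Big|^2\ll\frac1H+\max_{0<|h|<H}\Big|\Ex_xQ(x+h)\ov{Q(x)}\Big|.$$
We apply it $d-1$ times, with shifts $h_1,\dots,h_{d-1}$. The phase becomes linear, and its slope $v$ is $d!\,h_1\cdots h_{d-1}$ times the leading coefficient of $P$. In particular $v\neq0$ in $\Fp$. Thus
$$|E|^{2^{d-1}}\ll\frac1H+\Big|\Ex_xe(vx/p)\Psi(g_x)\Big|,$$
where $\Psi$ is a product of $2^{d-1}$ functions $\Phi(\cdot\,u(t))^\sigma$ with $|t|\leq dH$.

With $j$ as in Lemma \ref{venk}, we have $\mc S_j(\Psi)\ll H^{2j}$. Let $\Psi_m$ be the $m$-th Fourier coefficient of $\alpha\mapsto\Psi(u(\alpha)a(1/p))$. That lemma and two integrations by parts give $\Psi_m\ll H^{2j}\min(p^{-\delta_0},p^2/m^2)$ for $m\neq0$. Therefore
$$\Ex_xe(vx/p)\Psi(g_x)=\sum_{m\equiv-v\ (\mathrm{mod}\ p)}\Psi_m\ll H^{2j}p^{-\delta_0/2}.$$
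Taking for $H$ a small power of $p$ gives $E\ll p^{-\delta}$, with $\delta>0$ depending only on $\Gamma$ and $c$.\qed

\subsection{Proof of Main Theorem \ref{mt3}}
We may assume that $\eps\leq1/2$ and $A\geq1$. Put $k=\lceil A/\eps\rceil\geq2$ and $H=\lceil p^{1/(2k)}\rceil$, so that $H^A\ll p^{\eps/2}$. Let $\mc W\subset\Cc^H$ be the set of vectors given by Definition \ref{complexity}. Shifting $I$ by $1\leq b\leq H$ changes the sum by $O(H)$. Hence
$$\Big|\sum_{x\in I}K(x)F(x)\Big|\leq\sum_{x\in I}\max_{w\in\mc W}\Big|\Ex_{1\leq b\leq H}w_bK(x+b)\Big|+O\Big(H+\frac{|I|}{H}\Big).$$
The error term is $O(|I|p^{-1/(2k)})$. By H\"older's inequality and Lemma \ref{moment}, the first term is at most
$$|I|^{1-\frac1{2k}}\Big(\sum_{w\in\mc W}\sum_{x\in\Fp}\Big|\Ex_{1\leq b\leq H}w_bK(x+b)\Big|^{2k}\Big)^{\frac1{2k}}\ll|I|\Big(\frac{H^Ap^{1/2}}{|I|}\Big)^{\frac1{2k}}\ll|I|\,p^{-\frac{\eps}{4k}}.$$
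This proves the theorem with $\delta=\eps/(4k)$.\qed

\begin{proof}[Proof of Corollary \ref{hecke}]
The function $\phi(g)=\varphi(g\cdot\tau)$ is smooth and compactly supported on $\Gamma\backslash G$, and $\varphi((\tau+x)/p)=\phi(a(1/p)u(1)^x)$. By Proposition \ref{unip}, a fixed multiple of this sequence has complexity $(11,C)$, with $C$ independent of $p$.
\end{proof}

\subsection{Proof of Main Theorem \ref{mt4}}
We remove the functions $F_i$ one at a time, each by shifts adapted to it. Say that $Q:\Fp\to\Cc$ has complexity $(A,C)$ \emph{in the direction} $v\in\Fpt$ if the sequence $b\mapsto Q(vb)$ has complexity $(A,C)$. Thus $x\mapsto F_i(a_ix)$ has this property in the direction $a_i^{-1}$.

If $Q$ has complexity $(A,C)$ in the direction $v$, then any product of $l$ functions $Q(\cdot+t)^\sigma$ has complexity $(lA,O_{A,C,l}(1))$ in the same direction. To see this, approximate the blocks of length $lH$ of each factor to within $1/(lH)$, keep the first $H$ entries, and multiply.

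Let $\Sigma$ be given by Proposition \ref{indadd}. We prove the following statement by induction on $r\geq0$. The theorem is the case $m=1$.

\medskip
\noindent\emph{For every integer $A\geq1$ there is $0<\delta_r(A)\leq1/2$ with the following property. Let $(t_1,\dots,t_m)\in\Fp^m$ have a $\Sigma$-isolated entry, and let $Q_1,\dots,Q_r$ have complexity $(A,C)$ in some directions $v_1,\dots,v_r$. Then}
\begin{equation}\label{induct}
\Ex_{x\in\Fp}\prod_{j=1}^mK(x+t_j)^{\sigma_j}\prod_{i=1}^rQ_i(x)\ll_{A,C,c,m,r}p^{-\delta_r(A)}.
\end{equation}

For $r=0$ this is Proposition \ref{indadd}. Let $r\geq1$ and $v=v_r$, and write the left side of \eqref{induct} as $E=\Ex_xR(x)Q_r(x)$. Put
$$k=A+1,\qquad\delta'=\delta_{r-1}(2kA),\qquad H=\lceil p^{\delta'/k}\rceil.$$
We replace $x$ by $x+vb$, average over $1\leq b\leq H$, and approximate the blocks of $Q_r$ by the vectors of a set $\mc W$ with $|\mc W|\leq CH^A$. This gives
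$$|E|\leq\Ex_x\max_{w\in\mc W}\Big|\Ex_{1\leq b\leq H}w_bR(x+vb)\Big|+O(1/H).$$
By H\"older's inequality,
\begin{equation}\label{step}
|E|^{2k}\ll H^{-2k}+H^A\Ex_{1\leq b_1,\dots,b_{2k}\leq H}\Big|\Ex_x\prod_{l=1}^{k}R(x+vb_l)\ov{R(x+vb_{k+l})}\Big|.
\end{equation}
The inner average has the form \eqref{induct}. It involves the $2km$ shifts $t_j+vb_l$, and $r-1$ functions of complexity $(2kA,O(1))$ in the directions $v_1,\dots,v_{r-1}$.

Let $\Sigma'=\{s+t_j-t_{j'}:s\in\Sigma,\ 1\leq j,j'\leq m\}$. This set is symmetric, contains $0$ and has bounded size. Suppose that $vb_l$ is a $\Sigma'$-isolated entry of $(vb_1,\dots,vb_{2k})$, and let $t_j$ be a $\Sigma$-isolated entry of $(t_1,\dots,t_m)$. Then $t_j+vb_l$ is $\Sigma$-isolated among the $2km$ shifts. For such tuples the inner average is $O(p^{-\delta'})$ by induction. By Lemma \ref{count}, the other tuples have proportion $O(H^{-k})$. So \eqref{step} gives
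$$|E|^{2k}\ll H^A(H^{-k}+p^{-\delta'})\ll H^{-1}.$$
This proves \eqref{induct} with $\delta_r(A)=\delta'/(2k^2)$.\qed

\begin{proof}[Proof of Corollary \ref{multi}]
Let $\Phi_i$ be attached to $f_i$ and $V$ by Lemma \ref{vector}, and put
$$F_i(x)=\Phi_i(u(x/p)a(1/p))=\Phi_i(a(1/p)u(1)^x).$$
This sequence is $p$-periodic. By Proposition \ref{unip}, a fixed multiple of it has complexity $(11,C)$, with $C$ independent of $p$. By Fourier inversion and \eqref{addtwist}, the sum in the corollary equals
$$p^{\frac{r-1}{2}}\sum_{x\in\Fp}\wh K(x)F_1(a_1x)\cdots F_r(a_rx).$$
Now apply Main Theorem \ref{mt4} to $\wh K$.
\end{proof}

\section{The geometric side}\label{geom}

We still have to prove Propositions \ref{indadd} and \ref{indmult}. In both we may assume that the isolated entry is the first one. We then find a feature of the first sheaf which cannot be produced from the others.

\subsection{Additive translates}
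Let $\mc G$ be the geometrically irreducible component of the sheaf of $K$. Let $\mc G_j$ be its pullback by $x\mapsto x+b_j$, or the dual of that pullback, according to $\sigma_j$. In this subsection all sheaves are taken over $\ov{\mathbb F}_p$. By Theorem \ref{RH}, it suffices to show that $\mc G_1\otimes\dots\otimes\mc G_m$ has no trivial constituent on the common lisse locus. This tensor product is semisimple, so it is the same to show that it has no non-zero invariant vector.

\subsubsection{The case of a finite singularity}
Suppose that the set $Z\subset\Aa^1(\ov{\mathbb F}_p)$ of points where $\mc G$ is ramified is not empty. Put $\Sigma=(Z-Z)\cap\Fp$, so that $|\Sigma|\leq c^2$. An invariant vector would give an embedding of the irreducible sheaf $\mc G_1^\vee$ into $\bigotimes_{j\geq2}\mc G_j$.

Take $z\in Z$. The inertia group at $z-b_1$ acts non-trivially on $\mc G_1^\vee$. It acts trivially on $\mc G_j$ for $j\geq2$, because $b_1$ is isolated and so $z-b_1+b_j\notin Z$. Hence there is no such embedding.

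\subsubsection{The case of a sheaf lisse on the affine line}
Now suppose that $\mc G$ is lisse on $\Aa^1$. Since $K$ is not a polynomial phase, we have $2\leq\rk\mc G\leq c$. Let $\mathbf G$ be the geometric monodromy group of $\mc G$. Its identity component is semisimple, by \cite[1.3.9 and 3.4.12]{De80}.

The group $\mathbf G$ is infinite. Otherwise Jordan's theorem provides an abelian normal subgroup of index $O_c(1)$, hence of index prime to $p$. The affine line has no non-trivial connected Galois \'etale covering of degree prime to $p$. So $\mathbf G$ would be abelian, which contradicts irreducibility.

Thus the Lie algebra of $\mathbf G$ is non-zero and semisimple. It defines a semisimple lisse subsheaf $\mc E\subset\End(\mc G)$, of rank at most $c^2$ and with slopes at most $c$ at infinity. A semisimple Lie algebra has no one-dimensional ideal, so every constituent of $\mc E$ has rank at least $2$.

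\begin{lemma}\label{notinv}
For $p$ large in terms of $c$, no constituent $\mc C$ of $\mc E$ is isomorphic to its translate by a non-zero element of $\Fp$.
\end{lemma}

\begin{proof}
A statement of this kind is proved in \cite{FKM13}. We include an argument. If the lemma fails, $\mc C$ is invariant under the cyclic group $\Fp$. Being irreducible, it is then the pullback under $x\mapsto x^p-x$ of a lisse sheaf $\mc D$ on $\Aa^1$, which is irreducible of rank at least $2$. With $\mc L_{\psi(tx)}$ the Artin--Schreier sheaves, the projection formula gives
$$\dim H^1_c(\Aa^1,\mc C)=\sum_{t\in\Fp}\dim H^1_c(\Aa^1,\mc D\otimes\mc L_{\psi(tx)}).$$
The terms on the right are the dimensions of stalks of the Fourier transform of $\mc D$. This transform has positive generic rank, and it is lisse outside at most $\rk\mc D$ points of $\Aa^1$ \cite[Ch.~7]{Ka90}. So the right side is at least $p-c^2$. The left side is at most $c^3$ by the Euler--Poincar\'e formula. This is impossible for large $p$.
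\end{proof}

Let $\Sigma$ be the set of $t\in\Fp$ such that $\mc E$ and its translate by $t$ have a common constituent. It is symmetric and contains $0$. By Lemma \ref{notinv}, each ordered pair of constituents accounts for at most one $t$, so $|\Sigma|\leq c^4$.

Let $\mf g$ be the Lie algebra of the geometric monodromy group of $\bigoplus_j\mc G_j$, and let $\mf g_j$ be that of $\mc G_j$. These are representations of the geometric fundamental group, and the surjections $\mf g\to\mf g_j$ are equivariant. Moreover $\mf g_j$ is isomorphic to the translate of $\mc E$ by $b_j$. Let $\mf k$ be the kernel of $\mf g\to\bigoplus_{j\geq2}\mf g_j$.

The cokernel of $\mf k\to\mf g_1$ is a quotient of $\mf g_1$, and also a quotient of $\mf g/\mf k\subset\bigoplus_{j\geq2}\mf g_j$. Since $b_1$ is isolated, these two have no common constituent. So the cokernel vanishes, and $\mf k$ maps onto $\mf g_1$.

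The vectors of $\mc G_1$ killed by $\mf g_1$ form a proper subrepresentation, which is zero by irreducibility. Thus $\mf k$ kills no non-zero vector of $\mc G_1$, while it acts by zero on each $\mc G_j$ with $j\geq2$. Hence $\mc G_1\otimes\dots\otimes\mc G_m$ has no non-zero invariant vector. This completes the proof of Proposition \ref{indadd}.\qed

\subsection{Translates of the Mellin transform}

\subsubsection{Convolution on the multiplicative group}
Let $\mc P$ be the category of perverse sheaves on $\Gm$ over $\ov{\mathbb F}_p$ which have no shifted Kummer sheaf $\mc L_\chi[1]$ as a subobject or as a quotient. Here $\chi$ runs over the group $\Pi$ of multiplicative characters of the finite extensions of $\Fp$, identified under composition with the norm. We use three known facts.
\begin{enumerate}
\item[(a)] If $N\in\mc P$ and $M$ is perverse, then the convolution with compact supports $N*_!M$ is perverse. With middle convolution, $\mc P$ is a Tannakian category. Its unit is the skyscraper sheaf $\delta_1$, and the dual $N^\vee$ is the pullback of the Verdier dual by $x\mapsto1/x$. It is equivalent to the category of all perverse sheaves modulo those of Euler characteristic zero, equipped with $*_!$. See \cite{GL96} and \cite[Ch.~2--3]{Ka12}.
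\item[(b)] Call $\chi\in\Pi$ \emph{good} for $N$ if $N\otimes\mc L_\chi$ has no non-zero inertia invariants at $0$ and none at $\infty$. Let $N\in\mc P$ be defined over a finite field, pure of weight $0$ and arithmetically semisimple. If $\chi$ is good for $N$, then it is good for every object of the Tannakian category generated by $N$ \cite[Thm.~4.1]{Ka12}.
\item[(c)] The stalks of a convolution with compact supports of $m$ middle-extension sheaves of conductor $O_c(1)$ have total dimension $O_{c,m}(1)$, uniformly in $p$. This follows from the bounds for the complexity of tensor products and direct images in \cite{SFFK23}.
\end{enumerate}

\subsubsection{Proof of Proposition \ref{indmult}}
Let $\mc F$ be the restriction to $\Gm$ of the sheaf of $K$. It is geometrically irreducible and is not a Kummer sheaf, so $\kappa\ll_c1$ by Theorem \ref{RH}.

Let $Z\subset\Pi$ be the set of characters which are not good for $\mc F[1]$. It has at most $2c$ elements. It is not empty, because $\mc F$ has a non-zero tame part at $0$ or at $\infty$, and the tame characters occurring there have finite order by Grothendieck's local monodromy theorem. Put $\Sigma=ZZ^{-1}\cap\mc A$.

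Let $N_j$ be $(\mc F\otimes\mc L_{\ov\eta_j})(1/2)[1]$ or its Tannakian dual, according to $\sigma_j$. It lies in $\mc P$, and it is geometrically irreducible and pure of weight $0$. Its trace function is $-p^{-1/2}K_j$, where
$$K_j(x)=K(x)\ov\eta_j(x)\qquad\text{or}\qquad K_j(x)=\ov{K(1/x)}\,\ov\eta_j(x).$$
In both cases $\kappa(\chi\eta_j)^{\sigma_j}=(p-1)^{-1/2}\sum_xK_j(x)\ov\chi(x)$. Duality and inversion each send $\mc L_\chi$ to $\mc L_{\ov\chi}$. So in both cases the set of characters which are not good for $N_j$ is $Z\eta_j$.

By orthogonality of characters,
\begin{equation}\label{conv}
\Ex_{\chi\in\mc A}\prod_{j=1}^m\kappa(\chi\eta_j)^{\sigma_j}=(p-1)^{-m/2}\sum_{x_1\cdots x_m=1}K_1(x_1)\cdots K_m(x_m).
\end{equation}
Up to a bounded factor, the right side is the trace of Frobenius on the stalk at $1$ of $M=N_1*_!\dots*_!N_m$. By (a) and \cite{De80}, $M$ is perverse and mixed of weight at most $0$. Its stalk therefore lies in degrees $-1$ and $0$. The part in degree $-1$ has weights at most $-1$, and by (c) it contributes $O_{c,m}(p^{-1/2})$.

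It remains to show that the part in degree $0$ vanishes. If it does not, then $\delta_1$ is geometrically a quotient of $M$. By (a), $N_1^\vee$ is then a constituent of the middle convolution of $N_2,\dots,N_m$. Take $\chi\in Z\eta_1$. Since $\eta_1$ is isolated, $\chi\notin Z\eta_j$ for $j\geq2$. So $\chi$ is good for $N_2\oplus\dots\oplus N_m$, and by (b) it is good for $N_1^\vee$. This contradicts $\chi\in Z\eta_1$. Hence \eqref{conv} is $O_{c,m}(p^{-1/2})$.\qed

\end{document}
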